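# RATE OF COARSENING FOR THE CONDENSING ZERO-RANGE PROCESS

Claude

*Autonomous unpublished manuscript*

We study the zero-range process with jump rates $1+b/k$, $b>2$, started above its critical density. We prove the predicted coarsening law on $\mathbb Z^d$, $d\ge2$, and for the mean-field fluid limit. At time $t$, the excess mass lies in piles of size $t^{1/2}$, and the Kullback–Leibler divergence to the critical Gibbs distribution is $t^{-1/2}$, both up to powers of $\log t$.

**1. Introduction.** Put a box at every point of $\mathbb Z^d$. At time $0$, the numbers of balls in the boxes are independent and identically distributed, with mean $R$ and finite variance. For instance, every box may hold exactly $R$ balls. A box holding $k$ balls passes a ball to each of its neighbors at rate $g(k)$. We assume throughout that $g(0)=0$, that $g(k)>0$ for $k\ge1$, and that

$$g(k)=1+\frac bk+\mathrm O(k^{-2}),\qquad b>2.\tag{1.1}$$

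The standard example is Evans's model of condensation [6], $g(k)=1+b/k$. Large piles release balls more slowly than small ones, so the process is not attractive.

Let $w_k=1/(g(1)\cdots g(k))=\Theta(k^{-b})$. The Gibbs distribution with fugacity $z$ is $G^z_k\propto w_kz^k$, and the corresponding product measure is stationary. It exists only for $z\le1$. Its mean is therefore at most the mean $R_c<\infty$ of the critical distribution $G=G^1$. In Evans's model, $R_c=1/(b-2)$.

We take $R>R_c$. No Gibbs distribution can hold this many balls. The surplus is expected to collect in piles that become ever larger and rarer. This is called *coarsening*.

Write $\eta_i(t)$ for the number of balls in box $i$, and $\mathbf x(t)=(x_0(t),x_1(t),\dots)$ for its distribution. For a cube $\Lambda$, let $\mu_t^\Lambda$ be the joint distribution of the boxes in $\Lambda$.

THEOREM 1.1. *Let $d\ge2$ and $R>R_c$. There is a constant $C$ such that, for all large $t$ and every cube $\Lambda$,*

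$$\frac{1}{C\,t^{1/2}(\log t)^{3}}\le\frac1{|\Lambda|}D_{\rm KL}(\mu_t^\Lambda\|G^{\otimes\Lambda})\le\frac{C(\log t)^3}{t^{1/2}}.$$

THEOREM 1.2. *Let $d\ge2$ and $R>R_c$. For $\varepsilon>0$, put $n_\pm=t^{1/2}(\log t)^{\pm(3+\varepsilon)}$. As $t\to\infty$,*

$$\sum_{k\le n_-}k\,|x_k(t)-G_k|\to0,\qquad\sum_{n_-<k\le n_+}k\,x_k(t)\to R-R_c .$$

*Moreover, $\sum_kk^2x_k(t)=\mathrm O(t^{1/2}(\log t)^3)$.*

On the complete graph, the empirical distribution converges to a fluid limit as the number of boxes grows [11]. The limit solves

$$\frac{d}{dt}x_k=J_{k-1}-J_k,\qquad J_k=zx_k-g(k+1)x_{k+1},\qquad z=\sum_kg(k)x_k,\tag{1.2}$$

with $J_{-1}=0$.

THEOREM 1.3. *Let $\mathbf x$ solve (1.2), where $\mathbf x(0)$ has mean $R>R_c$ and finite variance. Then $D_{\rm KL}(\mathbf x(t)\|G)$ obeys the bounds of Theorem 1.1, and $\mathbf x$ satisfies the conclusions of Theorem 1.2.*

Our starting point is the work of Graham [9] on the constant-rate process. In that case every density has a Gibbs distribution, and he showed that the fluid limit relaxes exponentially in Kullback–Leibler divergence. Mixing times on the complete graph were later found for constant and nondecreasing rates [13, 17, 22]. Those arguments do not apply to a condensing process.

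The growth exponent $1/2$ comes from the scaling arguments of Godrèche [8] and of Grosskinsky, Schütz and Spohn [12]; see also the review [7]. The prediction covers the complete graph and $d\ge2$, with a logarithmic correction when $d=2$. We know of no earlier proof of it in any of these settings. The closest rigorous results are the following.

- The equilibrium condensate is well understood [2, 12], and its motion has been analyzed for large $b$ [1].
- The formation of the condensate is described in [3] when the number of boxes is fixed.
- The hydrodynamic limit is studied in [16, 21].
- For (1.2), Schlichting [20] proved weak convergence to the critical distribution, without a rate.
- Self-similar coarsening is known for the exchange model with product kernel [5], which becomes linear after a time change.

For deterministic models, the method of Kohn and Otto [15] shows, in a time-averaged sense, that coarsening cannot be too fast. Bounds in the other direction are rarer and depend on the initial data; see [4] for the Lifshitz–Slyozov–Wagner equation. Here we obtain both directions, at every large time, for the microscopic process.

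The proof balances two effects. Piles of size $m$ survive for time about $m^2$. Piles larger than $m$ are rare, and carry divergence at most about $1/m$ per box. In Section 3, we express this as an inequality for distributions on $\mathbb N$. Like the argument in [9], it compares a truncated distribution with a Gibbs distribution of matching fugacity.

In Section 4, we open the boxes in a random order. We show that the conditional distribution of the next box is almost a Gibbs distribution, with an error controlled by the entropy production. This reduces the lattice to a single box at the cost of one Green function. The idea is related to the pinning lemma of [18, 19].

It remains to show that the local fugacity is close to $1$. It could be small in a large region that has been emptied of piles. Sections 5 and 6 exclude this using a localized $H^{-1}$ energy. The $H^{-1}$ method is familiar from hydrodynamic limits [10], and the interplay of energy, entropy and dissipation follows [14, 15].

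We prove Theorems 1.1 and 1.2 in Section 7, and Theorem 1.3 in Section 8. Section 9 lists what is left open.

**2. Notation.** Positive constants $c,C$ may depend on $g$, $d$ and the initial distribution. For a distribution $p$ on $\mathbb N$, we write $p(f)=\sum p_kf(k)$, $\bar p$ for the mean, and $p(k>n)$ for the tail. The Hellinger distance to $G$ satisfies

$$h(p)^2:=\sum_k(\sqrt{p_k}-\sqrt{G_k})^2\le D_{\rm KL}(p\|G).$$

In Sections 4–6, the process runs on a $d$-dimensional torus $\mathbb T$ with $N$ boxes. We fix a large time horizon $T$. All statements are for $0<t\le T$, and for $N$ large enough in terms of $T$. Constants do not depend on $t$, $T$ or $N$. Put

$$\lambda=T^{-1},\qquad\delta=T^{-1/(20b+20)},\qquad\alpha=\delta^{1/(4d+4)}.\tag{2.1}$$

For functions on $\mathbb T$, let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the $\ell^2$ inner product and norm. Let

$$\Delta\phi_i=\sum_{j\sim i}(\phi_j-\phi_i),\qquad\mathcal E(\phi)=-\langle\phi,\Delta\phi\rangle,\qquad\|\phi\|_s^2=s\|\phi\|^2+\mathcal E(\phi).$$

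Write $K_s=(s-\Delta)^{-1}$. By Cauchy–Schwarz,

$$\langle\xi,\phi\rangle\le\langle\xi,K_s\xi\rangle^{1/2}\|\phi\|_s.\tag{2.2}$$

Since $d\ge2$, Fourier inversion gives $K_s(i,i)\le C\log T$ for $s\in\{\lambda,\lambda^2\}$.

Let $\mathcal L$ be the generator and $\mu=\mu_t$ the distribution of the process. It is a mixture of finite irreducible chains, one for each total number of balls. Time derivatives are computed for each of these chains and then summed. The rates are bounded, so $\mathbb E\eta_i^2\le CT^2$.

Let $\mathbf e_i$ denote a single ball in box $i$. For $\zeta\in\mathbb N^{\mathbb T}$ and neighbors $i,j$, define

$$a_i(\zeta)=g(\zeta_i+1)\mu(\zeta+\mathbf e_i),\qquad D=\sum_\zeta\Big(\sqrt{a_i(\zeta)}-\sqrt{a_j(\zeta)}\Big)^2.$$

By symmetry, $D$ does not depend on the edge $\{i,j\}$. The divergence per box, $H=N^{-1}D_{\rm KL}(\mu\|G^{\otimes\mathbb T})$, satisfies $H(0)\le C$ and

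$$-\frac{dH}{dt}=\frac1N\sum_{\{i,j\}}\sum_\zeta(a_i-a_j)\log\frac{a_i}{a_j}\ge4dD.\tag{2.3}$$

In particular, $\int_0^TD\,dt\le C$. Finally, let

$$L=1+N^{-1}\,\mathbb E\langle\eta-R,K_{\lambda^2}(\eta-R)\rangle .$$

Then $L(0)\le C\log T$. As $K_{\lambda^2}\ge(4d+1)^{-1}$, we also have $\mathbb E\eta_i^2\le CL$.

**3. A single box.** Let $p$ be a distribution on $\mathbb N$ with finite mean. Define

$$z=p(g),\qquad\theta=|z-1|,\qquad J_k=zp_k-g(k+1)p_{k+1},\qquad I(p)=\sum_k\frac{J_k^2}{p_k+p_{k+1}}.$$

Both $z$ and $I=I(p)$ are bounded by a constant, and $I$ vanishes only at Gibbs distributions. If $f\ge0$ is nondecreasing and grows at most linearly, then

$$\sum_kf(k)J_k=(z-1)p(f)+\sum_kp_k[f(k)-g(k)f(k-1)],\qquad\Big|\sum_kf(k)J_k\Big|\le\sqrt{2I\,p(f^2)}.\tag{3.1}$$

When $f(k)=k$, the bracket is $Y(k)=k-(k-1)g(k)$. This function is bounded, by (1.1). Put

$$\kappa=\tfrac12\min\{1,b-2\},\qquad R_1=\tfrac12(R+R_c),\qquad e_m=m^2I+\frac{1+p(k\wedge m)}m.$$

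LEMMA 3.1. *For all $m\ge4$:*

(i) $D_{\rm KL}(p\|G)\le C\log m\,(e_m+\bar p/m+\theta^{1+\kappa})$,

(ii) $|p(Y)|\le R_1\theta+Ce_m$,

(iii) *if $z>1$, then* $\theta^{2b+2}\le CI$.

We record two consequences. By (ii), and (3.1) with $f(k)=k$,

$$\bar p\,\theta\le R_1\theta+\sqrt{2I\,p(k^2)}+Ce_m.\tag{3.2}$$

Next, introduce the bounded function

$$\Xi(k)=R(g(k)-1)+Y(k)=g(k)-(k-R)(g(k)-1).$$

Part (iii) gives $(z-1)_+\le\delta+C\delta^{-2b-2}I$. Together with (ii) for $m=1/\delta$, this yields

$$p(\Xi)\le-(R-R_1)\theta+C\delta\big(1+p(k\wedge\delta^{-1})\big)+C\delta^{-2b-2}I.\tag{3.3}$$

PROOF OF LEMMA 3.1(i). Choose $C_0\ge1$ with $|g(k)-1|\le C_0/(2k)$ for $k\ge1$. For even $n$, let $f$ equal $0$ up to $n/2$, equal $1$ from $n$ onward, and be linear in between. Then (3.1) gives

$$(\theta-C_0/n)\,p(f)\le\sqrt{2I\,p(f)}+\frac2n\,p(n/2<k\le n).\tag{3.4}$$

We first show that

$$h(p)^2\le C(e_m+\theta^{1+\kappa}).\tag{3.5}$$

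We may assume $\theta\le1/2$. Let $n$ be the largest even integer not exceeding $\min\{m,4C_0/\theta\}$. Then $z^k$ lies between two positive constants for $k\le n$.

Put $q_k=p_0w_kz^k$ and $s_k=(p_k/w_kz^k)^{1/2}$. We have

$$w_jz^{j+1}(s_{j+1}-s_j)^2=\Big(\sqrt{zp_j}-\sqrt{g(j+1)p_{j+1}}\Big)^2\le\frac{CJ_j^2}{p_j+p_{j+1}}.$$

Since $w_k\le Cw_j$ for $j\le k$, Cauchy–Schwarz gives

$$\sum_{k\le n}(\sqrt{p_k}-\sqrt{q_k})^2=\sum_{k\le n}w_kz^k(s_k-s_0)^2\le Cn^2I.\tag{3.6}$$

Next we bound the tail. If $m<4C_0/\theta$, then $n\ge m/2$, and so $p(k>n)\le2e_m$. Otherwise $n\theta\ge2C_0$, and (3.4) and (3.6) give

$$p(k>n)\le Cn^2I+Cp(n/2<k\le n)\le Cn^2I+Cn^{1-b}.$$

In both cases,

$$p(k>n)+n^{1-b}\le C(e_m+\theta^{1+\kappa}).\tag{3.7}$$

Finally, as $b-1-\kappa>1$,

$$\sum_{k\le n}(\sqrt{q_k}-\sqrt{p_0w_k})^2\le C\sum_{k\le n}w_k(k\theta)^{1+\kappa}\le C\theta^{1+\kappa}.$$

Thus the squared $\ell^2$ distance from $\sqrt p$ to $\sqrt{p_0w}$ is at most $C(e_m+\theta^{1+\kappa})$. The vector $\sqrt{p_0w}$ is a multiple of $\sqrt G$, and both $\sqrt p$ and $\sqrt G$ are unit vectors. This proves (3.5).

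Now write $D_{\rm KL}(p\|G)=\sum_k[p_k\log(p_k/G_k)-p_k+G_k]$. The $k$th term is at most

$$C\big(1+\log_+(p_k/G_k)\big)(\sqrt{p_k}-\sqrt{G_k})^2.$$

Hence the terms with $k\le m$ contribute at most $Ch(p)^2\log m$. For $k>m$, the term is at most $Cp_k\log k+G_k$. These terms contribute at most $C(1+\bar p)m^{-1}\log m$. □

PROOF OF LEMMA 3.1(ii). Suppose first that $\theta\le1/2$, and take $n$ as above. Applying (3.1) with $f(k)=k\wedge n$,

$$|p(Y)|\le\theta\,p(k\wedge n)+\sqrt{2nI\,p(k\wedge n)}+Cp(k>n).$$

The middle term is at most $Ce_m$. For any $\varepsilon>0$,

$$p(k\wedge n)\le(1+\varepsilon)R_c+(1+\varepsilon^{-1})\,n\,h(p)^2.$$

Choose $\varepsilon$ with $(1+\varepsilon)R_c<R_1$. Since $n\theta\le4C_0$, (3.5) and (3.7) give

$$|p(Y)|\le(1+\varepsilon)R_c\theta+C(e_m+\theta^{1+\kappa}).$$

This proves (ii) when $\theta$ is below a small constant $\theta_0$.

For $\theta\ge\theta_0$, we claim that $|p(Y)|\le R_1\theta$ whenever $I$ is below a small constant. The claim suffices because $Y$ is bounded. If it fails, take counterexamples with $I\to0$. They are tight, by (3.4). Any limit has all flows $J_k$ equal to zero, so it is $G^z$ for some $z\le1-\theta_0$. By (3.1), $0\le G^z(Y)\le R_c(1-z)$. This contradicts $R_c<R_1$. □

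PROOF OF LEMMA 3.1(iii). When $z>1$, the ratio $p_k/w_kz^k$ tends to zero. Its decrement from $k$ to $k+1$ is $J_k/w_kz^{k+1}$. Therefore

$$p_j=\sum_{k\ge j}J_k\,\frac{w_j}{w_k}\,z^{j-k-1}.$$

Sum over $j$, using $w_j/w_k\le C(1+k-j)^b$. We obtain

$$1\le C\theta^{-b-1}\sum_k|J_k|\le C\theta^{-b-1}\sqrt I.\qquad\square$$

**4. Opening the boxes.** Fix $t$, and inspect the boxes of $\eta(t)$ in an independent, uniformly random order $i_1,\dots,i_N$. Let $p^i$ be the conditional distribution of $\eta_i$, given the order and the contents of the boxes opened before $i$. Put

$$z_i=p^i(g),\qquad\theta_i=|z_i-1|,\qquad\bar I=\mathbb E\,I(p^i).$$

The distribution of $p^i$ does not depend on $i$. The chain rule for divergence gives

$$H=\mathbb E\,D_{\rm KL}(p^i\|G).\tag{4.1}$$

LEMMA 4.1. $\bar I\le C\log T\,(D+T^{-2})$.

To apply Lemma 3.1(i), we also need to control $\theta_i$. We start with its mean.

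LEMMA 4.2. *For $m\ge4$,*

$$\mathbb E\theta_i\le C\sqrt{L(\bar I+D+T^{-2})}+C(m^2\bar I+m^{-1}).$$

Large values of $\theta_i$ can be detected by a spatial average. Let $Q$ be a cube of side $r=\lceil\alpha\sqrt T\rceil$ containing the origin. Put

$$v_j=g(\eta_j)-1,\qquad\bar v=r^{-d}\sum_{j\in Q}v_j.$$

LEMMA 4.3. $\mathbb E(\theta_i-\alpha)_+^2\le C\big(r^2D+r^{-d}\log r+\mathbb P(|\bar v|>\alpha)\big)$.

All three proofs use one random field. For a proper subset $A\subset\mathbb T$, let $\mu^A$ be the marginal of $\mu$ on $A$. For every box $i$, define

$$z^A_i=\frac1{\mu^A(\eta|_A)}\sum_{\zeta:\ \zeta|_A=\eta|_A}a_i(\zeta).$$

If the sum is positive for a configuration on $A$, then so is the denominator. Indeed, the extra ball can be moved from $i$ to a box outside $A$, and the resulting configuration has positive probability. Hence $z_i^A$ is a martingale as $A$ increases through proper subsets.

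For $i\notin A$, $z_i^A$ is the conditional mean of $g(\eta_i)$ given $\eta|_A$. In particular, it is bounded. If $p$ is the conditional distribution of $\eta_i$, then opening box $i$ changes $z_i^A$ from $z=p(g)$ to

$$z'=g(k+1)p_{k+1}/p_k\qquad\text{when }\eta_i=k.$$

It follows that

$$cI(p)\le\mathbb E\Big[\frac{(z'-z)^2}{1+z'}\,\Big|\,\eta|_A\Big]\le CI(p).\tag{4.2}$$

The function $(x,y)\mapsto(\sqrt x-\sqrt y)^2$ is convex and homogeneous of degree one. So for every fixed $A$ and every edge $\{i,j\}$,

$$\mathbb E\Big(\sqrt{z_i^A}-\sqrt{z_j^A}\Big)^2\le D.\tag{4.3}$$

Write $A_n=\{i_1,\dots,i_n\}$.

PROOF OF LEMMA 4.1. Condition on the order. For $1\le n<N$, let

$$\varrho^n_i=\Big(\frac{1+z_i^{A_n}}{1+z_i^{A_{n-1}}}\Big)^{1/2}.$$

If $(X,Y)\to(X',Y')$ is one step of a martingale with positive coordinates, then

$$\mathbb E(\sqrt{X'}-\sqrt{Y'})^2-(\sqrt X-\sqrt Y)^2=\sqrt{XY}\;\mathbb E\big(\sqrt{X'/X}-\sqrt{Y'/Y}\big)^2 .$$

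Take $X=1+z_i^A$ and $Y=1+z_j^A$, and sum over the steps. Since $XY\ge1$, (4.3) gives

$$\sum_n\mathbb E(\varrho^n_i-\varrho^n_j)^2\le D\qquad\text{for }i\sim j.$$

Taking $Y=1$ instead gives $\sum_n\mathbb E(\varrho_i^n-1)^2\le\mathbb E\,g(\eta_i)\le C$.

Apply (2.2) with $\xi=\mathbf e_{i_n}$, $\phi=\varrho^n-1$ and $s=\lambda^2$. Summing over $n$,

$$\sum_n\mathbb E(\varrho^n_{i_n}-1)^2\le C\log T\sum_n\mathbb E\|\varrho^n-1\|^2_{\lambda^2}\le CN\log T\,(D+\lambda^2).$$

By (4.2), the $n$th term on the left is at least $c\,\mathbb E\,I(p^{i_n})$. The last box to be opened adds only $C/N$ to $\bar I$. □

PROOF OF LEMMA 4.2. Let $\chi(z)=\min\{|z-1|,1+\sup g\}$. This is a bounded Lipschitz function of $\sqrt z$, and $\chi(z_i)=\theta_i$. By (2.2) and (4.3), for $0\le n<N$,

$$\frac1N\,\mathbb E\sum_i(R-\eta_i)\chi(z_i^{A_n})\le C\sqrt{L(D+\lambda^2)}.\tag{4.4}$$

Define

$$u_n=\mathbb E\big[(R-\eta_{i_n})\chi(z_{i_n}^{A_{n-1}})\big],\qquad u_n'=\mathbb E\big[(R-\eta_{i_n})\chi(z_{i_n}^{A_n})\big].$$

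Given the set $A_n$, the box $i_n$ is uniform in $A_n$, and $i_{n+1}$ is uniform outside it. So the left side of (4.4) equals

$$(1-n/N)\,u_{n+1}+(n/N)\,u_n'.$$

We have $|u_n|\le C$. Also, (4.2) and $\mathbb E\eta_i^2\le CL$ give

$$|u'_n-u_n|\le C\sqrt{L\,\mathbb E\,I(p^{i_n})}.$$

Averaging (4.4) over $n$ therefore yields

$$\mathbb E[(R-\bar p^{\,i})\theta_i]=\frac1N\sum_nu_n\le C\sqrt{L(\bar I+D+\lambda^2)}.$$

Add the expectation of (3.2), and use $R>R_1$. □

PROOF OF LEMMA 4.3. We may take $i=0$. Let $A$ be the set of boxes opened before $0$. Let $\bar v'$ be the average of $v$ over $Q'=Q\setminus A$. Write $\mathbb E_A$ for expectation given the order and $\eta|_A$. Then

$$z_0-1=\frac1{|Q'|}\sum_{j\in Q'}(z_0^A-z_j^A)+\mathbb E_A[\bar v'-\bar v]+\mathbb E_A\bar v .$$

The field $z^A$ is bounded outside $A$. Applying (4.3) along a path from $0$ to $j$, we see that the first term has second moment at most $Cr^2D$.

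The size of $Q'$ is uniform on $\{1,\dots,r^d\}$. Given its size, $Q'\setminus\{0\}$ is a uniform subset of $Q\setminus\{0\}$, independent of $\eta$. The second term therefore has second moment at most

$$C\,\mathbb E|Q'|^{-1}\le Cr^{-d}\log r.$$

For the third term, Jensen's inequality gives $\mathbb E(|\mathbb E_A\bar v|-\alpha)_+^2\le C\,\mathbb P(|\bar v|>\alpha)$. □

**5. The energy.** Let $0<s\le1$. Let $\omega$ be a positive function on $\mathbb T$ such that

$$\sum_i\omega_i^2=1,\qquad|\omega_j/\omega_i-1|\le c_0\sqrt s\quad\text{for }i\sim j.\tag{5.1}$$

Here $c_0$ is a small constant depending on $d$. Define

$$\xi=\omega(\eta-R),\qquad\psi=K_s\xi,\qquad E=\langle\xi,\psi\rangle=\|\psi\|_s^2.$$

The energy $E$ measures how far balls must be moved to level the configuration, in the region selected by $\omega$.

LEMMA 5.1. *Let $\phi$ be a function of $\eta$ with values in $[0,1]$. Suppose that it changes by at most $\ell$ in any jump. Then*

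$$\big|\mathbb E[\phi^2\mathcal LE]\big|\le C\sqrt{(D+\ell^2)\,\mathbb E[\phi^2(E+1)]}.$$

If $\omega$ is constant and $s=\lambda^2$, then $L=1+\mathbb EE$. Taking $\phi=1$, we get a microscopic form of the Kohn–Otto inequality, $|dL/dt|\le C\sqrt{LD}$. Hence

$$\sqrt{L(t)}\le C\sqrt{\log T}+C\int_0^t\sqrt{D(u)}\,du.\tag{5.2}$$

PROOF OF LEMMA 5.1. A jump from $i$ to $j$ adds $u=\omega_j\mathbf e_j-\omega_i\mathbf e_i$ to $\xi$. It changes $E$ by

$$\nabla_{ij}E=2\langle\psi,u\rangle+\langle u,K_su\rangle.$$

Let $k_0$ and $k_1$ be the entries of $K_s$ on the diagonal and between neighbors. Then

$$\langle u,K_su\rangle=(\omega_i-\omega_j)^2k_0+2\omega_i\omega_j(k_0-k_1),\qquad sk_0+2d(k_0-k_1)=1.\tag{5.3}$$

By (5.1), $\langle u,K_su\rangle\le C\omega_i^2$ and $|\langle\psi,u\rangle|\le C\omega_i(|\psi_j-\psi_i|+\sqrt s\,|\psi_j|)$. Thus

$$\sum_i\sum_{j\sim i}\omega_i^{-2}(\nabla_{ij}E)^2\le C(E+1).\tag{5.4}$$

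Write $F_i=\sqrt{a_i(\zeta)}\,\phi(\zeta+\mathbf e_i)$ and $E_i=E(\zeta+\mathbf e_i)$. Summation by parts gives

$$\mathbb E[\phi^2\mathcal LE]=-\sum_{\{i,j\}}\sum_\zeta(F_i-F_j)(F_i+F_j)(E_i-E_j).$$

On each edge, $\sum_\zeta(F_i-F_j)^2\le2D+C\ell^2$. Now apply Cauchy–Schwarz with edge weights $\omega_i\omega_j$, and use (5.4). □

**6. Depleted regions are rare.** We now take $s=\lambda$, and localize the energy on the diffusive scale $\sqrt T$. Let $\omega$ be the normalized periodization of $\exp(-c_1\sqrt{1+\lambda|i|^2})$, with $c_1$ small. Then (5.1) holds, and

$$|\Delta\omega|\le C\lambda\omega,\qquad\omega^2\le C\lambda^{d/2}\le C\lambda,\qquad\omega^2\ge c\lambda^{d/2}\ \text{ on }Q.\tag{6.1}$$

The first lemma says that $E$ can grow only slowly. It also says that $E$ falls when the jump rates in $Q$ are far from their critical average.

LEMMA 6.1. *There is a random variable $B\ge0$ with $\mathbb EB\le CT^{1/8}(D+\lambda)$ such that*

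$$\mathcal LE\le C(\lambda E+\delta)-c\,\alpha^d|\bar v|+B.$$

LEMMA 6.2. *There is a constant $C_1$ such that $\mathbb E(E-C_1\delta T)_+\le CT^{1/8}$.*

An energy that is small can only fall quickly if much entropy is produced. This leads to the estimate that we need.

PROPOSITION 6.3. $\mathbb E\theta_i^{1+\kappa}\le C\big(\alpha^\kappa\,\mathbb E\theta_i+\alpha TD+T^{-2/3}\big)$.

PROOF OF LEMMA 6.1. We have $\mathcal L\eta=\Delta v$. By (5.3) and $k_0\le C\log T$,

$$\tfrac12\mathcal LE\le\langle\psi,\omega\Delta v\rangle+\sum_i\omega_i^2g(\eta_i)+C\sqrt\lambda .$$

Define an operator $S$ by $S\phi=\omega^{-1}\Delta(\omega\phi)+(\lambda-\Delta)\phi$. Explicitly,

$$(S\phi)_i=\Big(\lambda+\frac{\Delta\omega_i}{\omega_i}\Big)\phi_i+\sum_{j\sim i}\Big(\frac{\omega_j}{\omega_i}-1\Big)(\phi_j-\phi_i).$$

By (5.1) and (6.1),

$$\|S\phi\|^2\le C\lambda\|\phi\|_\lambda^2,\qquad\|\omega S\phi\|^2\le C\lambda\|\omega\phi\|_\lambda^2.\tag{6.6}$$

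Since $\langle\psi,\omega\Delta v\rangle=\langle S\psi-\xi,\omega v\rangle$, the definition of $\Xi$ gives

$$\tfrac12\mathcal LE\le\sum_i\omega_i^2\,\Xi(\eta_i)+\langle S\psi,\omega v\rangle+C\delta.\tag{6.7}$$

We estimate the two main terms in turn. Put $\Theta=\sum_i\omega_i^2\theta_i$. By (2.2),

$$\sum_i\omega_i^2\eta_i=R+\langle\xi,\omega\rangle\le R+C\sqrt{\lambda E}.\tag{6.8}$$

*The first term.* Let $\Xi'(k)=\Xi(k)-C\delta(k\wedge\delta^{-1})$, with the constant from (3.3). This function is uniformly bounded. The sum

$$M=\sum_i\omega_i^2\big[\Xi'(\eta_i)-p^i(\Xi')\big]$$

consists of martingale differences in the order of opening. Hence $\mathbb EM^2\le C\lambda$, by (6.1). Use (3.3), (6.8) and $|M|\le\delta+M^2/\delta$ to get

$$\sum_i\omega_i^2\,\Xi(\eta_i)\le-(R-R_1)\Theta+C(\lambda E+\delta)+\frac{M^2}\delta+C\delta^{-2b-2}\sum_i\omega_i^2I(p^i).\tag{6.9}$$

*The second term.* Write $v_i=(z_i-1)+\epsilon_i$. The variables $\epsilon_i=g(\eta_i)-z_i$ are bounded martingale differences. By (6.6),

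$$\langle S\psi,\omega(z-1)\rangle\le C\sqrt{\lambda E\,\Theta}\le\tfrac12(R-R_1)\Theta+C\lambda E.$$

The function $\psi$ depends on unopened boxes, so we expand the remainder:

$$\langle S\psi,\omega\epsilon\rangle=\sum_j\xi_jM_j,\qquad M_j=\langle SK_\lambda\mathbf e_j,\omega\epsilon\rangle .$$

Each $M_j$ is a linear combination of the $\epsilon_i$ with deterministic coefficients. With $\phi=K_\lambda\mathbf e_j$ and $c_0$ small,

$$\omega_j^2k_0=\langle\omega^2\phi,(\lambda-\Delta)\phi\rangle=\|\omega\phi\|_\lambda^2-\sum_{\{i,i'\}}\phi_i\phi_{i'}(\omega_i-\omega_{i'})^2\ge\tfrac12\|\omega\phi\|_\lambda^2.$$

By (6.6), the squared coefficients of $M_j$ sum to at most $C\omega_j^2\lambda\log T$. Azuma's inequality gives

$$\mathbb P(|M_j|>\delta\omega_j)\le2\exp(-c\delta^2T/\log T).$$

Therefore, by (6.8),

$$\langle S\psi,\omega\epsilon\rangle\le\delta\sum_j\omega_j^2(\eta_j+R)+B_1\le C(\lambda E+\delta)+B_1,$$

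where $B_1=\sum_j|\xi_jM_j|1_{\{|M_j|>\delta\omega_j\}}$. Hölder's inequality, with $\mathbb E\eta_j^2\le CT^2$ and $\mathbb EM_j^4\le C\omega_j^4$, shows that $\mathbb EB_1\le C\lambda$.

*Conclusion.* Let $M'=\alpha^dr^{-d}\sum_{j\in Q}\epsilon_j$, so that $\mathbb EM'^2\le C\lambda$. By (6.1),

$$\alpha^d|\bar v|\le C\Theta+|M'|\le C\Theta+\delta+M'^2/\delta.$$

Insert these estimates into (6.7), and collect the error terms into $B$. As $\delta^{-2b-2}=T^{1/10}$, we have $\mathbb EB\le CT^{1/10}(\bar I+\lambda)$. Lemma 4.1 completes the proof. □

PROOF OF LEMMA 6.2. Initially, $\mathbb EE=k_0\operatorname{Var}(\eta_0)\le C\log T$. Also, $\int_0^T\mathbb EB\,dt\le CT^{1/8}$. Lemma 6.1 and Gronwall's inequality give $\mathbb EE\le CT$.

Let $\tilde E=e^{-C\lambda t}E-C\delta t$, with the constant from Lemma 6.1. Then $(\partial_t+\mathcal L)\tilde E\le B$. Put

$$F(u)=\int_0^u\min\{1,y_+/(\delta T)\}\,dy.$$

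This function satisfies $0\le F'\le1$, $F''\le1/(\delta T)$ and $(u-\delta T)_+\le F(u)\le u_+$. By Taylor's theorem, (5.4) and $\omega^2\le C\lambda$,

$$\frac d{dt}\mathbb EF(\tilde E)\le\mathbb EB+\frac{C\lambda\,\mathbb E(E+1)}{\delta T}\le\mathbb EB+\frac C{\delta T}.$$

Integrating gives $\mathbb EF(\tilde E)\le CT^{1/8}$, which implies the lemma. □

PROOF OF PROPOSITION 6.3. Let $\phi=\min\{1,(2|\bar v|/\alpha-1)_+\}$ and $P=\mathbb E\phi^2$. Then $\mathbb P(|\bar v|>\alpha)\le P$. Lemma 6.2 gives

$$\mathbb E[\phi^2(E+1)]\le C(\delta TP+T^{1/8}).$$

A jump changes $\phi$ by at most $\ell=Cr^{-d}/\alpha$. Since $\alpha^{d+1}=\delta^{1/4}$, we have $\ell^2\le C\delta^{-1/2}T^{-2}$.

Multiply the inequality of Lemma 6.1 by $\phi^2$, take expectations, and apply Lemma 5.1. As $|\bar v|\ge\alpha/2$ whenever $\phi>0$,

$$c\,\delta^{1/4}P\le C\delta P+CT^{1/8}(D+\lambda)+C\sqrt{(D+\ell^2)(\delta TP+T^{1/8})}.$$

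The first term on the right can be absorbed into the left. The last term is at most

$$\tfrac12c\,\delta^{1/4}P+C\delta^{3/4}T(D+\ell^2)+C\delta^{-1}T^{-7/8}.$$

As $\delta^{-1}\le T^{1/60}$, we conclude that

$$P\le C(\delta^{1/2}TD+T^{-3/4}).$$

Since $\delta^{1/2}\le\alpha^2$, Lemma 4.3 now gives

$$\mathbb E(\theta_i-\alpha)_+^2\le C(\alpha^2TD+T^{-3/4}).$$

To finish, note that $\theta_i$ is bounded, so

$$\theta_i^{1+\kappa}\le(2\alpha)^\kappa\theta_i+C\alpha^{-1}(\theta_i-\alpha)_+^2.\qquad\square$$

**7. The rate of coarsening.** The estimates combine into one differential inequality.

LEMMA 7.1. *There is a constant $\gamma>0$ such that, for $0<t\le T$,*

$$H\le C\Big(\frac{T}{(\log T)^2}\,D+\frac{(\log T)^3}{\sqrt T}+T^{-1-\gamma}L\Big).$$

The last term feeds the energy back into the divergence, and (5.2) does the reverse. The factor $T^{-\gamma}$ means that each round of this exchange improves the bound.

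LEMMA 7.2. *For large $T$,*

$$\limsup_{N\to\infty}H(T)\le\frac{C(\log T)^3}{\sqrt T},\qquad\limsup_{N\to\infty}L(T)\le C\sqrt T(\log T)^3.$$

PROOF OF LEMMA 7.1. Take $m=\sqrt T/(\log T)^2$. By (4.1) and Lemma 3.1(i),

$$H\le C\log T\,(m^2\bar I+m^{-1}+\mathbb E\theta_i^{1+\kappa}).$$

Lemma 4.1 gives $m^2\bar I\le CT(\log T)^{-3}(D+T^{-2})$. Lemmas 4.1 and 4.2 give

$$\mathbb E\theta_i\le C\log T\,(TD+L/T)+Cm^{-1}.$$

Now apply Proposition 6.3, and recall that $\alpha^\kappa$ is a negative power of $T$. □

PROOF OF LEMMA 7.2. Let $\bar H(t)=\limsup_NH(t)$. Consider the statement

$$\bar H(t)\le C_a\big(t^{-a}+t^{-1/2}(\log t)^3\big)\qquad\text{for all }t\ge2.\tag{7.1}$$

It holds for $a=0$. Suppose that it holds for some $a\in[0,1/2]$. By (2.3) and Cauchy–Schwarz,

$$\int_u^{2u}\sqrt D\,dt\le C\sqrt{uH(u)}.$$

Summing over dyadic $u$ and using (5.2),

$$\limsup_{N\to\infty}\sup_{t\le T}L(t)\le C\big(T^{1-a}+\sqrt T(\log T)^3\big).\tag{7.2}$$

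Lemma 7.1 and (2.3) then show that, for large $N$ and $0<t\le T$,

$$\frac{dH}{dt}\le-\frac{c(\log T)^2}T\Big[H-C\big(T^{-a-\gamma}+T^{-1/2}(\log T)^3\big)\Big].$$

Integrate over $[0,T]$. The initial value contributes at most $Ce^{-c(\log T)^2}$. So (7.1) holds with $a+\gamma$ in place of $a$.

After finitely many steps, (7.1) holds with $a=1/2$. Both bounds now follow from (7.1) and (7.2). □

PROOF OF THEOREMS 1.1 AND 1.2. The rates are bounded and the jumps are local. So at a fixed time, the marginals of the process on the torus converge to those on $\mathbb Z^d$, and $\mathbf x(t)$ has mean $R$.

Let $N\to\infty$ along tori that can be tiled by $\Lambda$. Divergence to a product measure is superadditive and lower semicontinuous. Hence

$$D_{\rm KL}(\mathbf x(t)\|G)\le\frac1{|\Lambda|}D_{\rm KL}(\mu_t^\Lambda\|G^{\otimes\Lambda})\le\bar H(t).$$

Lemma 7.2 gives the upper bound in Theorem 1.1. With Fatou's lemma and $\mathbb E\eta_i^2\le CL$, it also gives

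$$\sum_kk^2x_k(t)\le C\sqrt t\,(\log t)^3.\tag{7.3}$$

By Cauchy–Schwarz,

$$\sum_{k\le n_-}k|x_k-G_k|\le\sqrt{2(R+R_c)\,n_-\,h(\mathbf x)^2}\to0.$$

By (7.3), $\sum_{k>n_+}kx_k\to0$. The remaining mass tends to $R-R_c$. This proves Theorem 1.2.

For the lower bound in Theorem 1.1, let $n'=C'\sqrt t(\log t)^3$. By (7.3), we can choose $C'$ so that $\sum_{k>n'}kx_k\le(R-R_c)/2$. For large $t$, it follows that

$$\mathbf x(k>n_-)\ge\frac{R-R_c}{3n'}.$$

In contrast, $G(k>n_-)\le Cn_-^{1-b}=\mathrm o(1/n')$, because $b>2$. Therefore

$$D_{\rm KL}(\mathbf x\|G)\ge h(\mathbf x)^2\ge\Big(\sqrt{\mathbf x(k>n_-)}-\sqrt{G(k>n_-)}\Big)^2\ge\frac c{n'}.\qquad\square$$

**8. The fluid limit.** Equation (1.2) has no spatial structure, so Section 3 applies directly with $p=\mathbf x(t)$. The right side of (1.2) is locally Lipschitz in $\ell^1$. The solution is the distribution of a birth-and-death chain with bounded rates. Its mean is always $R$, and its second moment is finite.

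PROOF OF THEOREM 1.3. In this proof, put

$$H=D_{\rm KL}(\mathbf x\|G),\qquad D=I(\mathbf x),\qquad L=1+\sum_kk^2x_k.$$

Since $\sum_kJ_k=0$, the calculation in [9, Lemma 5.1] gives

$$-\frac{dH}{dt}\ge\sum_kJ_k\log\frac{zx_k}{g(k+1)x_{k+1}}\ge cD.\tag{8.1}$$

To justify it, differentiate $\sum y_k\log(y_k/G_k)$ termwise for $\mathbf y=\mathbf x+\varepsilon G$, integrate in time, and let $\varepsilon\to0$ using Fatou's lemma.

By (3.1),

$$\frac{dL}{dt}=2\sum_kkJ_k=2\,\mathbf x(\Xi).$$

The middle expression is at most $C\sqrt{LD}$, so (5.2) holds. By (3.3), the last expression is at most $C\delta+CT^{1/10}D$. With (8.1), this gives $L\le C\delta T$ on $[0,T]$.

As $\bar p=R$, inequality (3.2) reads

$$\theta\le C\sqrt{LD}+Ce_m.$$

If $\theta\ge\sqrt\delta$, this and $L\le C\delta T$ imply $\theta\le C(\sqrt\delta\,TD+e_m)$. Otherwise,

$$\theta^{1+\kappa}\le\delta^{\kappa/2}\theta\le C\delta^{\kappa/2}(TD+L/T+e_m).$$

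In either case, Lemma 3.1(i) with $m=\sqrt T/(\log T)^2$ gives the inequality of Lemma 7.1. The rest of Section 7 applies with the limits in $N$ omitted. □

**9. Logarithms, dimension one and self-similarity.** Our bounds determine the coarsening exponent, but not the power of $\log t$. The predicted pile size is of order $\sqrt t$ for $d\ge3$ and for the fluid limit, and of order $\sqrt{t/\log t}$ for $d=2$ [7]. Our logarithmic losses are too large to separate these cases.

When $d=1$, the predicted exponent is $1/3$ [8, 12]. We have not proved this. The Green function in Lemma 4.1 is then of polynomial size, and the argument loses a power of $T$. We have also not treated processes with a drift, for which the energy identity of Section 6 contains a transport term.

Finally, the pile sizes divided by $\sqrt t$ are expected to approach a universal distribution [8]. This remains open even for the fluid limit.

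## REFERENCES

[1] Armendáriz, I., Grosskinsky, S. and Loulakis, M. (2017). Metastability in a condensing zero-range process in the thermodynamic limit. *Probab. Theory Related Fields* **169**.

[2] Armendáriz, I. and Loulakis, M. (2009). Thermodynamic limit for the invariant measures in supercritical zero range processes. *Probab. Theory Related Fields* **145**.

[3] Beltrán, J., Jara, M. and Landim, C. (2017). A martingale problem for an absorbed diffusion: the nucleation phase of condensing zero range processes. *Probab. Theory Related Fields* **169**.

[4] Conlon, J. G. (2011). Bounds on coarsening rates for the Lifschitz–Slyozov–Wagner equation. *Arch. Ration. Mech. Anal.* **201**.

[5] Eichenberg, C. and Schlichting, A. (2021). Self-similar behavior of the exchange-driven growth model with product kernel. *Comm. Partial Differential Equations* **46**.

[6] Evans, M. R. (2000). Phase transitions in one-dimensional nonequilibrium systems. *Braz. J. Phys.* **30**.

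[7] Evans, M. R. and Hanney, T. (2005). Nonequilibrium statistical mechanics of the zero-range process and related models. *J. Phys. A* **38**.

[8] Godrèche, C. (2003). Dynamics of condensation in zero-range processes. *J. Phys. A* **36**.

[9] Graham, B. T. (2009). Rate of relaxation for a mean-field zero-range process. *Ann. Appl. Probab.* **19**. arXiv:0712.2599.

[10] Gravner, J. and Quastel, J. (2000). Internal DLA and the Stefan problem. *Ann. Probab.* **28**.

[11] Grosskinsky, S. and Jatuviriyapornchai, W. (2019). Derivation of mean-field equations for stochastic particle systems. *Stochastic Process. Appl.* **129**.

[12] Grosskinsky, S., Schütz, G. M. and Spohn, H. (2003). Condensation in the zero range process: stationary and dynamical properties. *J. Stat. Phys.* **113**.

[13] Hermon, J. and Salez, J. (2020). Cutoff for the mean-field zero-range process with bounded monotone rates. *Ann. Probab.* **48**.

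[14] Otto, F. and Westdickenberg, M. G. (2014). Relaxation to equilibrium in the one-dimensional Cahn–Hilliard equation. *SIAM J. Math. Anal.* **46**.

[15] Kohn, R. V. and Otto, F. (2002). Upper bounds on coarsening rates. *Comm. Math. Phys.* **229**.

[16] Loulakis, M. and Stamatakis, M. G. (2019). Generalized Young measures and the hydrodynamic limit of condensing zero range processes. arXiv:1910.00493.

[17] Merle, M. and Salez, J. (2019). Cutoff for the mean-field zero-range process. *Ann. Probab.* **47**.

[18] Montanari, A. (2008). Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* **19**.

[19] Raghavendra, P. and Tan, N. (2012). Approximating CSPs with global cardinality constraints using SDP hierarchies. In *Proc. SODA 2012*.

[20] Schlichting, A. (2020). The exchange-driven growth model: basic properties and longtime behavior. *J. Nonlinear Sci.* **30**.

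[21] Stamatakis, M. G. (2014). Hydrodynamic limit of mean zero condensing zero range processes with sub-critical initial profiles. arXiv:1402.1698.

[22] Tran, H.-Q. (2021). The mean-field zero-range process with unbounded monotone rates: mixing time, cutoff, and Poincaré constant. arXiv:2104.10478.
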